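# An isolated sofic group with property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite sofic group with Kazhdan's property (T) that is isolated in the space of marked groups. It is therefore finitely presented, not residually finite, and not a limit of amenable groups. This strengthens Cornulier's theorem on isolated non-amenable sofic groups. Combined with a theorem of Alekseev and Thom, it disproves a conjecture of Hayes and Kunnawalkam Elayavalli.

## 1. Introduction

A finitely generated group is *isolated* if it is an isolated point of the space of marked groups. By [CGP], this holds if and only if the group is finitely presented and *finitely discriminable*, meaning that some finite set of non-trivial elements meets every non-trivial normal subgroup. A finitely generated group is *LEF* if it is a limit of finite groups. A *Kazhdan group* is a group with property (T).

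### Previous results

Gromov asked whether every finitely generated sofic group is a limit of amenable groups. Cornulier [Cor] answered this by constructing an isolated, non-amenable group that is (locally residually finite)-by-abelian, and hence sofic. His group maps onto $\mathbb Z^2$. He noted that infinite isolated Kazhdan groups exist [CGP], but that their soficity was unknown. The closest related results are the following.

* Thom [Th] constructed a Kazhdan group that is LEF but not residually finite, and so is not finitely presented. He also constructed a *hyperlinear* Kazhdan group that is not a limit of amenable groups.
* Kar and Nikolov [KN] found further finitely presented sofic groups that are not limits of amenable groups. These are non-trivial amalgams, so they are not Kazhdan.
* Chaudkhari, Juschenko and Muliarchyk [CJM] proved that Thompson's groups are sofic. Thus $T$ and $V$ are isolated, simple, non-amenable sofic groups. They have the Haagerup property [Fa], so they contain no infinite Kazhdan subgroup.
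* For large $n$, the Brin–Thompson groups $nV$ are isolated and Kazhdan, but they are not sofic [SS].
* Alekseev and Thom [AT, Theorem A] proved that a Kazhdan group is LEF if it has a sofic embedding whose centralizer acts ergodically on the Loeb space. Hayes and Kunnawalkam Elayavalli [HK] conjectured that every sofic group has such an embedding.

To my knowledge, it has remained open whether every sofic Kazhdan group is LEF, and whether every finitely presented sofic Kazhdan group is residually finite. See the review of known examples in [AT].

### New results

**Theorem A.** *There is an infinite group $G$ that is isolated, sofic and Kazhdan. It is the semidirect product of an abelian normal subgroup of finite exponent and a finitely presented residually finite group.*

Thus "non-amenable" in Cornulier's result can be strengthened to "infinite with property (T)". Soficity must come from a different source, since a (locally residually finite)-by-abelian Kazhdan group is residually finite.

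Following [Cor], call a group *elementary sofic* if it is obtained from the trivial group by taking subgroups, directed unions, marked limits and extensions with amenable quotient.

**Corollary B.** *The finitely presented sofic Kazhdan group $G$ is not residually finite, not LEF, not a limit of amenable groups, and not elementary sofic. No sofic embedding of $G$ has a centralizer that acts ergodically on the Loeb space. In particular, the conjecture of Hayes and Kunnawalkam Elayavalli is false.*

The first half of the proof also gives an embedding theorem.

**Theorem C.** *Let $H$ be a finitely presented, residually finite Kazhdan group, let $L\le H$ be finitely generated and amenable, and let $p$ be a prime. Then the permutational wreath product $\mathbb F_p[H/L]\rtimes H$ embeds in a finitely presented sofic Kazhdan group.*

### Method

Section 3 shows that certain induced $H$-modules can be approximated on finite quotients of $H$. Section 4 places such a module in the "corner" of a finitely presented sofic Kazhdan group. Section 5 constructs a group $H$ and a faithful module whose non-zero submodules are detected by finitely many elements. Section 6 combines three such groups cyclically.

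Dividing a matrix group by part of its corner is an idea of Abels [Ab], used in [CGP, Cor, Th]. The commutation arguments below are in the spirit of [KM], and the analysis of the induced module follows Mackey's irreducibility argument.

## 2. Preliminaries

Rings are associative and unital. We write $\varepsilon_i$ for the standard basis columns, $e_{ij}(a)$ for the elementary matrices, $E_n(S)$ for the group they generate, and $\mathrm{St}_n(S)$ for the Steinberg group.

### Results used

Soficity passes to subgroups, finite direct products and finite extensions [ES]. The following criterion is immediate from the definition, by choosing a set-theoretic section of the quotient map.

**(S)** Let $\Gamma_0\lhd\Gamma$. Suppose that $\Gamma$ acts on a sequence of finite sets, and that the proportion of points fixed by $g$ tends to $1$ for $g\in\Gamma_0$ and to $0$ for $g\notin\Gamma_0$. Then $\Gamma/\Gamma_0$ is sofic.

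Property (T) passes to quotients and extensions. A countable group that is a set-theoretic product of finitely many Kazhdan subgroups is Kazhdan, because all its affine isometric actions on Hilbert spaces have bounded orbits [BHV].

We also use the following published theorems.

**(F1)** If $S$ is a finitely generated ring and $n\ge3$, then $S^n\rtimes E_n(S)$ is Kazhdan [EJ, Ka].

**(F2)** If $S$ is a finitely presented ring and $n\ge4$, then $\mathrm{St}_n(S)$ is finitely presented [KM].

**(F3)** Let $A$ be a free associative $\mathbb F_p$-algebra of finite rank, and let $n\ge4$. Then $GL_n(A)$ is generated by $E_n(A)$ and the invertible diagonal matrices over $\mathbb F_p$ [Coh]. Also $\mathrm{St}_n(A)\cong E_n(A)$, by [Si] and the vanishing of $K_2$ for finite fields. Thus $E_n(A)$ is finitely presented (see also [KM]) and has finite index in $GL_n(A)$.

**(F4)** A Noetherian ring $S$ of finite Krull dimension has finite stable rank [MR, Chapter 11]. Consequently, for all large $m$,
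$$GL_{m-1}(S)\cap E_m(S)=E_{m-1}(S),\qquad \ker\big(\mathrm{St}_m(S)\to E_m(S)\big)\cong K_2(S).$$
See [Va] and [vdK], respectively.

**(F5)** Let $S$ be Noetherian of finite global dimension, and let $\alpha$ be an automorphism of $S$. There are exact sequences
$$K_i(S)\to K_i(S[t^{\pm1};\alpha])\to K_{i-1}(S)\qquad(i\ge0),$$
where $K_{-1}(S)=0$ [Wa, Gr].

### Affine groups

**Lemma 1.** *Let $n\ge5$. Suppose that $E=E_n(S)$ is finitely presented and that the stabilizer of $\varepsilon_1$ in $E$ is finitely generated. Then $(S^n)^d\rtimes E$ is finitely presented for every $d$.*

*Proof.* Adjoin to $E$ generators $y_1,\dots,y_d$ that commute with the stabilizer of $\varepsilon_1$. For $v=g\varepsilon_1$, the element $[v]_\alpha=gy_\alpha g^{-1}$ is well defined. Impose the relations
$$[v]_\alpha[w]_\beta=[w]_\beta[v]_\alpha,\qquad [v+w]_\alpha=[v]_\alpha[w]_\alpha \tag{1}$$
for $(v,w)=(\varepsilon_1,\varepsilon_2)$. The resulting group $\Gamma$ is finitely presented and maps naturally to $(S^n)^d\rtimes E$. The relations (1) hold for all $(v,w)$ in the orbit $O=E(\varepsilon_1,\varepsilon_2)$. Row reduction shows that $(v,w)\in O$ whenever $v_j=1$, $v_h=0$ and $w_h=1$ for some $j\ne h$.

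Call a vector *short* if it has the form $\varepsilon_j+\varepsilon_i a$ with $i\ne j$. Let $N\le\Gamma$ be generated by all $[v]_\alpha$ with $v$ short. Given short vectors $v,w$, choose $h$ outside their supports. The pairs $(w,\varepsilon_h)$, $(v,\varepsilon_h)$ and $(v,w+\varepsilon_h)$ lie in $O$. Hence $[v]_\alpha$ commutes with $[w]_\beta=[w+\varepsilon_h]_\beta[\varepsilon_h]_\beta^{-1}$, and $N$ is abelian.

Fix $\alpha$ and omit it from the notation. For distinct $i,j,h$, relation (1) gives
$$[\varepsilon_j+\varepsilon_i a]\,[\varepsilon_h+\varepsilon_i b]=[\varepsilon_j+\varepsilon_h+\varepsilon_i(a+b)].$$
So $x_i(a)=[\varepsilon_j+\varepsilon_i a][\varepsilon_j]^{-1}$ is independent of $j$ and additive in $a$. Also $x_i(1)=[\varepsilon_i]$. These maps define a surjective homomorphism $(S^n)^d\to N$ that is a section of the natural map. Thus $N$ maps isomorphically onto $(S^n)^d$.

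It remains to show that $E$ normalizes $N$. Let $v$ be short and $g=e_{kl}(b)$, and write $gv=v+\varepsilon_k c$. Choose $h\notin\{k,l\}$ outside the support of $v$. Applying $e_{kh}(-c)g$ to $(v,\varepsilon_h)$ shows that $(gv,\varepsilon_h-\varepsilon_kc)\in O$. Therefore
$$[gv]=[v]\,[\varepsilon_h]\,[\varepsilon_h-\varepsilon_kc]^{-1}\in N.$$
Hence $\Gamma=N\rtimes E$. ∎

For a prime $p$, put $A_p=\mathbb F_p\langle z_1,z_2,z_3\rangle$ and
$$B_p=\left\{\begin{pmatrix}1&w\\0&g\end{pmatrix}: w\in \mathrm{Mat}_{1\times5}(A_p),\ g\in E_5(A_p)\right\}\le GL_6(A_p).$$
Its rows and columns are indexed by $0,\dots,5$. Inverse transposition, combined with reversal of words, identifies $B_p$ with $A_p^5\rtimes E_5(A_p)$.

The group $B_p$ is Kazhdan by (F1). It is residually finite because the ring $A_p$ is. It is finitely presented by Lemma 1 and (F3), since the stabilizer of $\varepsilon_1$ in $E_5(A_p)$ has finite index in the finitely generated group $A_p^4\rtimes GL_4(A_p)$.

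## 3. Approximable ideals

Let $H$ be a finitely generated residually finite group, and let $k$ be a finite field.

**Definition.** A left ideal $I\subset k[H]$ is *approximable* if there are

* a decreasing sequence of finite-index normal subgroups of $H$ with trivial intersection, with quotients $X_j$, and
* linear subspaces $Z_j\subset k[X_j]$,

such that, for every $r\in k[H]$,
$$\frac{|\{x\in X_j: xr\in Z_j\}|}{|X_j|}\longrightarrow
\begin{cases}1&\text{if } r\in I,\\0&\text{if } r\notin I.\end{cases}$$
Here $xr$ is computed in $k[X_j]$. The subspaces $Z_j$ need not be invariant.

A subgroup is *separable* if it is an intersection of finite-index subgroups.

**Lemma 2.** *Let $L_0\lhd L\le H$, with $L_0$ separable in $H$ and $\Lambda=L/L_0$ amenable. Let $P_0$ be a $k[\Lambda]$-module generated by a vector $\xi$. Then the annihilator $I$ of $1\otimes\xi\in k[H]\otimes_{k[L]}P_0$ is approximable.*

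*Proof.* Let $H_j$ be the intersection of the subgroups of index at most $j$. Fix a finite set $\mathcal R\subset k[H]$ and $\eta>0$. For all large $j$, we shall find a subspace $Z\subset k[H/H_j]$ such that
$$xr\in Z\iff r\in I\qquad\text{for all }r\in\mathcal R \tag{2}$$
holds for all but a proportion $\eta$ of the points $x\in H/H_j$. Since $k[H]$ is countable, this suffices.

Choose a finite set $T\ni1$ of representatives of distinct left cosets of $L$, and a finite set $\Sigma\subset L$ containing $1$, so that each $r\in\mathcal R$ can be written
$$r=\sum_{h\in T}h\,r_h,\qquad \operatorname{supp}r_h\subset\Sigma.$$
Then $r\in I$ if and only if $r_h\xi=0$ for all $h$. By amenability, there is a finite non-empty set $\Phi\subset\Lambda\subset H/L_0$ with
$$|T|\sum_{l\in\Sigma}|l\Phi\mathbin\triangle\Phi|<\eta|\Phi|.$$

Put $X=H/H_j$ and $Y=H/(H_jL_0)$. The group $X$ acts on $Y$. By separability, the projection $\pi:H/L_0\to Y$ is injective on $T\Sigma\Phi$ for large $j$.

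We use the standard device of a uniformly random linear order on $Y$. For $x\in X$, let $b(x)$ be the least element of $x\pi(\Phi)$, and write $b(x)=x\pi(\phi(x))$ with $\phi(x)\in\Phi$. Define a linear map
$$f:k[X]\to k[Y]\otimes_kP_0,\qquad f(x)=b(x)\otimes\phi(x)^{-1}\xi.$$

Let $l\in\Sigma$. The sets $x\pi(\Phi)$ and $x\pi(l\Phi)$ have different least elements with probability $|l\Phi\mathbin\triangle\Phi|/|l\Phi\cup\Phi|$. If $b(xl)=b(x)$, then $l\phi(xl)=\phi(x)$, and so
$$f(xl)=b(x)\otimes\phi(x)^{-1}l\xi.$$

Call $x$ *good* if $b(xhl)=b(xh)$ for all $h\in T$ and $l\in\Sigma$. The expected proportion of good points exceeds $1-\eta$. Fix an order for which the proportion exceeds $1-\eta$. For good $x$ and $r\in\mathcal R$,
$$f(xr)=\sum_{h\in T}b(xh)\otimes\phi(xh)^{-1}r_h\xi.$$
The points $b(xh)$ are distinct, since they lie in the disjoint sets $x\pi(h\Phi)$. Thus $f(xr)=0$ exactly when every $r_h\xi$ vanishes. So $Z=\ker f$ satisfies (2) at every good point. ∎

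## 4. The corner construction

Let $H$ be a finitely presented residually finite group, and let $k$ be a finite field of characteristic $p$. Put $R=k[H]$, $A=A_p$ and $B=B_p$.

Choose ring generators $\rho_1,\dots,\rho_s$ of $R$, and let $M=R^s$ be the free left module. The ring $\operatorname{End}_R(M)$ is generated by three maps: the cyclic shift of coordinates, the projection onto the first coordinate, and $(v_\alpha)\mapsto(v_\alpha\rho_\alpha)$. We therefore fix a surjection
$$A\twoheadrightarrow\operatorname{End}_R(M).$$

The group $B$ now acts $R$-linearly on the space of columns $M^6=M_0\oplus\dots\oplus M_5$, and it fixes $M_0$ pointwise. For a left ideal $I\subset R$, regard $I^s$ as a submodule of $M_0$ and put
$$N(H,I)=M^6/I^s.$$
This is a $k[H\times B]$-module. We call its submodule $M_0/I^s=(R/I)^s$ the *corner*.

**Proposition 3.** *Let $N=N(H,I)$.*

1. *The $B$-orbit of a single element generates $N$ as a group, and $N\rtimes B$ is Kazhdan.*
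2. *Suppose that $I$ is finitely generated. If $B'$ is a finitely presented group with a surjection onto $B$, then $N\rtimes(H\times B')$ is finitely presented.*
3. *If $I$ is approximable, then $N\rtimes(H\times B)$ is sofic.*
4. *If $R/I$ is a faithful $R$-module, then every non-zero $B$-invariant subgroup of $N$ meets the corner non-trivially.*

*Proof.* (1) The $A$-module $M$ is cyclic. Hence $M'=M_1\oplus\dots\oplus M_5$ is a quotient of the cyclic $\mathbb Z[E_5(A)]$-module $A^5$. By (F1), $W=M'\rtimes E_5(A)$ is Kazhdan. For $\tau=e_{01}(1)$ we have $N=M'+\tau M'$. This proves the first assertion. It also shows that $N\rtimes B$ is the product of the Kazhdan subgroups $\tau W\tau^{-1}$, $W$ and $B$.

(2) Since $k$ is finite, $I^s$ is finitely generated over $\mathbb F_p[H]$. So it suffices to treat $I=0$.

Multiplying the standard basis of $M$ by an $\mathbb F_p$-basis of $k$ gives a finite basis $Y$ of $M$ over $\mathbb F_p[H]$. Let $\Sigma$ be a finite symmetric generating set of $H$. For $\sigma\in\Sigma$, choose $a_\sigma\in A$ that acts on $M$ as right multiplication by $\sigma$. Choose a finite symmetric generating set $\Theta$ of $B'$ that contains a lift $\theta_{ji\sigma}$ of each $e_{ji}(a_\sigma)$, where $i\ge1$ and $j\ne i$.

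Adjoin to $H\times B'$ generators $y_i$, for $y\in Y$ and $0\le i\le5$, and write $y_i(h)=hy_ih^{-1}$. Impose the following finitely many relations.

* The generators $y_i$ commute with one another and satisfy $y_i^p=1$.
* For $\theta\in\Theta$, the conjugate $\theta y_i\theta^{-1}$ equals a chosen word in the elements $y'_j(h)$ that represents its value in $M^6$.

For $\theta=\theta_{ji\sigma}$, we choose these words to be
$$\theta y_i\theta^{-1}=y_i\,y_j(\sigma),\qquad \theta y_l\theta^{-1}=y_l\quad(l\ne i).$$
Because $H$ and $B'$ commute, the elements $y_i(h)$ generate a normal subgroup $\widetilde N$, with quotient $H\times B'$.

We show by induction on the length of $h$ that $y_j(h)$ commutes with $y'_l$ for all $y,y',j,l$. For $h=1$ this is a relation. Assume it for $h$, let $\sigma\in\Sigma$, and choose $i\in\{1,\dots,5\}\setminus\{j,l\}$. Conjugating $[y_i(h),y'_l]=1$ by $\theta_{ji\sigma}$ gives
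$$[\,y_i(h)\,y_j(h\sigma),\,y'_l\,]=1.$$
Hence $y_j(h\sigma)$ commutes with $y'_l$.

Conjugating by $H$, we see that $\widetilde N$ is an elementary abelian $p$-group. Its generators $y_i(h)$ map bijectively onto an $\mathbb F_p$-basis of $M^6$. Thus $\widetilde N\cong M^6$, as required.

(3) Let $\Gamma=M^6\rtimes(H\times B)$, and let $X_j,Z_j$ witness approximability. Put $M^{(j)}=k[X_j]^s$. This is the reduction of $M$ modulo a two-sided ideal of $R$, so the action of $A$ descends to it. Choose a decreasing sequence of finite-index normal subgroups $C_j\lhd B$, with trivial intersection, such that $C_j$ acts trivially on $(M^{(j)})^6$. Then
$$\Gamma_j=(M^{(j)})^6\rtimes(X_j\times B/C_j)$$
is a finite quotient of $\Gamma$. The zeroth summand $M_0^{(j)}$ is normal in $\Gamma_j$. Let $\Gamma$ act on the left cosets in $\Gamma_j$ of the subgroup $Z_j^s\le M_0^{(j)}$.

If $g\in\Gamma\setminus M_0$, then for large $j$ its image lies outside $M_0^{(j)}$. It then fixes no coset.

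Now let $g=(r_1,\dots,r_s)\in M_0$. If $u\in\Gamma_j$ has $X_j$-component $x^{-1}$, then
$$u^{-1}gu=(xr_1,\dots,xr_s)\quad\text{in }\Gamma_j.$$
So the proportion of cosets fixed by $g$ equals the proportion of $x\in X_j$ such that $xr_\alpha\in Z_j$ for all $\alpha$. This tends to $1$ if $g\in I^s$, and to $0$ otherwise. By (S), the group $\Gamma/I^s$ is sofic.

(4) Let $\nu\in N$ lie outside the corner. It has a non-zero component $v\in M_i$ with $i\ge1$, say with $v_\alpha\ne0$. By faithfulness, there is $r\in R$ with $v_\alpha r\notin I$. Choose $a\in A$ acting as right multiplication by $r$. Then $e_{0i}(a)\nu-\nu$ is a non-zero element of the corner. ∎

**Proof of Theorem C.** Take $k=\mathbb F_p$, and let $I$ be the annihilator of the trivial coset in $\mathbb F_p[H/L]$. It is generated by the elements $l-1$, where $l$ ranges over a finite generating set of $L$. It is approximable by Lemma 2, with $L_0=1$ and $P_0$ trivial. By Proposition 3, the group $N(H,I)\rtimes(H\times B)$ is finitely presented and sofic. It is the product of the Kazhdan groups $N(H,I)\rtimes B$ and $H$, and it contains $(R/I)\rtimes H$. ∎

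**Example.** Theorem C already yields a finitely presented sofic Kazhdan group that is not residually finite. Take $H=SL_3(\mathbb Z[1/2])$, $u=e_{12}(1)$ and $L=\langle u^2\rangle$. Since $u$ is conjugate to $u^4$, it has odd order in every finite quotient. The basis vector $\xi\in\mathbb F_p[H/L]$ of the trivial coset commutes with $u^2$ but not with $u$. So $[\xi,u]$ is non-trivial and dies in every finite quotient.

## 5. A faithful module with detectable submodules

**Proposition 4.** *Let $p\ge7$ be prime. There is a finitely presented, residually finite Kazhdan group $H$ that has $B_p$ as a retract and has the following property. For every finite field $k$ containing an element of multiplicative order $p$, there is a finitely generated approximable left ideal $I\subset k[H]$ such that $P=k[H]/I$ satisfies:*

1. *$P$ is a faithful $k[H]$-module;*
2. *there is $\delta\in P$ such that, for every $s$, every non-zero submodule of $P^s$ meets the finite subspace $(k\delta)^s$ non-trivially.*

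The proof occupies this section. Write $A=A_p$ and $B=B_p$.

### 5.1. The group

Let $\lambda=(1+\sqrt2)^3>8$. Let $Q$ be the group of affine maps of $\mathbb R$ generated by
$$t_1(x)=x+1,\qquad t_2(x)=x+\sqrt2,\qquad t_3(x)=\lambda x.$$
Then $Q\cong\mathbb Z^2\rtimes\mathbb Z$, and each element is uniquely of the form $t_1^{n_1}t_2^{n_2}t_3^{n_3}$. Put $D=\mathbb F_p[Q]$.

The eight maps $x\mapsto(x+j)/\lambda$, for $0\le j\le7$, send $[0,1)$ onto disjoint subintervals. They therefore freely generate a free submonoid of $Q$. Name them $z_1,z_2,z_3,r_1,\dots,r_5$. This embeds $A$ in $D$, and
$$A+r_1A+\dots+r_5A\quad\text{is a direct sum.} \tag{3}$$

The ring $D$ is finitely presented and residually finite, since $Q$ is. It is obtained from $\mathbb F_p$ by three skew Laurent extensions. Each ring in this tower is a Noetherian domain of finite Krull and global dimension [MR]. Applying (F5) three times shows that $K_i(D)$ is finitely generated for $i\le2$.

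Fix $m\ge5$ large enough for (F4), and put $E=E_m(D)$. By (F2) and (F4), the group $E$ is finitely presented. Define
$$J_0=\{b\in E:b\varepsilon_1=\varepsilon_1\},\qquad J=\{b\in E:b\varepsilon_1\in\varepsilon_1Q\}.$$
By (F4), $J_0\cong D^{m-1}\rtimes E_{m-1}(D)$, which is finitely generated. By Whitehead's lemma, $J$ contains every diagonal matrix with one entry $q\in Q$, another entry $q^{-1}$, and all remaining diagonal entries $1$. Hence $J/J_0\cong Q$, and $J$ is finitely generated.

Put
$$U=\mathrm{Mat}_{6\times m}(D),\qquad \Delta=B\times E,\qquad H=U\rtimes\Delta,$$
where $(a,b)\cdot u=aub^{-1}$. Equivalently,
$$H=\left\{\begin{pmatrix}a&u\\0&b\end{pmatrix}:a\in B,\ u\in U,\ b\in E\right\}\le GL_{6+m}(D).$$
Thus $H$ is residually finite and retracts onto $B$.

Inverse transposition, combined with the anti-automorphism $q\mapsto q^{-1}$ of $D$, identifies $U\rtimes E$ with $(D^m)^6\rtimes E$. This group is finitely presented by Lemma 1. It is Kazhdan, being a product of six copies of $D^m\rtimes E$. Since it is the kernel of $H\to B$, the group $H$ is finitely presented and Kazhdan.

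### 5.2. A subshift with a dense isolated orbit

Let $\widehat D=\mathbb F_p^Q$ be the compact space of formal sums $\omega=\sum_q\omega(q)q$. It is a $D$-bimodule containing $D$. Regard $-3,\dots,3$ as seven distinct elements of $\mathbb F_p$.

Define $\gamma\in\widehat D$ by $\gamma(1)=0$ and
$$\gamma(t_1^{n_1}t_2^{n_2}t_3^{n_3})=i\cdot\operatorname{sgn}(n_i),$$
where $i$ is the largest index with $n_i\ne0$. Directly from the definition,
$$(1-t_1)\gamma=\gamma(1-t_1)=1+t_1. \tag{4}$$
Since $D$ is a domain, it follows that
$$d\gamma\ne0\quad\text{and}\quad\gamma d\ne0\qquad\text{for }0\ne d\in D. \tag{5}$$

Let $\Omega_0$ be the set of functions $\omega:Q\to\{-3,\dots,3\}$ that satisfy the following *local rules* at every $q\in Q$. For $i=1,2,3$, the pair $(\omega(q),\omega(qt_i))$ has one of the forms
$$(j,j)\ \text{ with }|j|\ge i,\qquad (-i,j)\ \text{ with }|j|<i,\qquad (j,i)\ \text{ with }|j|<i.$$
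The set $\Omega_0$ is closed, invariant under left multiplication by $Q$, and contains $\gamma$.

**Lemma 5.** *The point $\gamma$ is isolated in $\Omega_0$, and $Q\gamma$ is dense in $\Omega_0$. Every $\omega\in\Omega_0\setminus Q\gamma$ satisfies $\omega(1-t_1)=0$.*

*Proof.* For $\omega\in\Omega_0$, the local rules give
$$|\omega(q)|<i\quad\Longrightarrow\quad\omega(qt_i^n)=i\cdot\operatorname{sgn}(n)\quad\text{for all }n\ne0. \tag{6}$$
Translate $\omega$ so that $e=|\omega(1)|$ is the minimum of $|\omega|$. For $i\le e$, only pairs $(j,j)$ can occur in direction $t_i$, so $\omega t_i=\omega$. In particular, $\omega$ is constant on $Q_e=\langle t_1,\dots,t_e\rangle$. Applying (6) successively for $i=e+1,\dots,3$ shows that $\omega=\gamma$ outside $Q_e$.

If $e=0$, then $\omega=\gamma$. Thus the open condition $\omega(1)=0$ isolates $\gamma$. If $e\ge1$, then $\omega t_1=\omega$, and $\omega$ is the limit of the translates $q\mapsto\gamma(t_e^nq)$ as $n\to+\infty$ or $n\to-\infty$, according to the sign of $\omega(1)$. ∎

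### 5.3. Characters of $U$

Identify $\widehat U=\mathrm{Mat}_{m\times6}(\widehat D)$ with $\operatorname{Hom}(U,\mathbb F_p)$ by the pairing
$$\langle\chi,u\rangle=\text{the coefficient of }1\in Q\text{ in }\operatorname{Tr}(\chi u).$$
The dual action of $\Delta$ is $(a,b)\cdot\chi=b\chi a^{-1}$. The rows of $\chi$ are indexed by $1,\dots,m$, and its columns by $0,\dots,5$.

Let $\mathbf r$ be the row $(1,r_1,\dots,r_5)$. For $\omega\in\widehat D$, let $\iota(\omega)=\varepsilon_1\omega\mathbf r$. This matrix has first row $(\omega,\omega r_1,\dots,\omega r_5)$, and its other rows are zero. Put
$$\Omega=\iota(\Omega_0),\qquad c=\iota(\gamma).$$
If $b\in J$ and $b\varepsilon_1=\varepsilon_1q$, then $b\,\iota(\omega)=\iota(q\omega)$. So $\Omega$ is compact and $J$-invariant, and $J_0$ fixes it pointwise. By Lemma 5, $c$ is isolated in $\Omega$ and $Jc$ is dense in $\Omega$.

**Lemma 6.**

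(a) *There is a clopen set $V\subset\widehat U$ with $\Omega=\bigcap_{b\in J}bV$.*

(b) *If $g\in\Delta$ and $gc\in\Omega$, then $g\in J$.*

(c) *The orbit $\Delta c$ is dense in $\widehat U$.*

(d) *The fixed set in $\widehat U$ of each non-trivial element of $\Delta$ is closed and nowhere dense.*

*Proof.* (a) Let $V$ consist of the matrices $\chi$ such that

* $\chi_{ij}(1)=0$ for $i\ge2$ and all $j$;
* $\chi_{1j}(1)=(\chi_{10}r_j)(1)$ for $j\ge1$;
* $\chi_{10}$ satisfies the local rules at $q=1$.

This set is clopen and contains $\Omega$. The diagonal matrices in $J$ can translate any specified row by any element of $Q$. So if $J\chi\subset V$, then the three conditions hold at every point of $Q$. This means that $\chi\in\Omega$.

(b) Write $g=(a,b)$, and let $d_1,\dots,d_m$ be the entries of $b\varepsilon_1$. We have $gc=(b\varepsilon_1)\gamma(\mathbf ra^{-1})$, and the zeroth entry of $\mathbf ra^{-1}$ is $1$. Column $0$ therefore gives $d_1\gamma\in\Omega_0$, and $d_i\gamma=0$ for $i\ge2$. By (5), $d_i=0$ for $i\ge2$, and hence $d_1\ne0$.

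By (4), $d_1\gamma(1-t_1)\ne0$. Lemma 5 now gives $d_1\gamma=q\gamma$ for some $q\in Q$. So $d_1=q$ and $b\in J$.

The first row of $gc$ must then equal $q\gamma\mathbf r$. Hence $\gamma(\mathbf ra^{-1}-\mathbf r)=0$. By (5), $\mathbf r(a^{-1}-1)=0$, and (3) gives $a=1$.

(c) For $0\ne w\in D$, the subgroup $Dw$ is dense in $\widehat D$. Indeed, an element $u$ of the dual group $D$ that annihilates $Dw$ satisfies $wu=0$, and so is zero. By (4), $D\gamma$ is dense as well.

Let $C$ be the closure of $E\varepsilon_1\gamma$ in $\widehat D^m$. Suppose that a column in $C$ has an entry $w$ with $Dw$ dense. By elementary row operations and passage to limits, its other entries can be changed arbitrarily without leaving $C$. Apply this first to the entry $\gamma$, and then to the second entry. We find that $C$ contains every column whose second entry lies in $D\setminus\{0\}$. These columns are dense, so $C=\widehat D^m$. Consequently, the closure of $\Delta c$ contains $v\mathbf ra$ for all $v\in\widehat D^m$ and $a\in B$.

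Let $F\le U$ be a finite subgroup. It suffices to show that every homomorphism $F\to\mathbb F_p$ is the restriction of some $v\mathbf ra$. By duality, this holds if we can choose $a\in B$ such that $\mathbf rau\ne0$ for all non-zero $u\in F$.

Take $a=\begin{pmatrix}1&w\\0&1\end{pmatrix}$ with $w\in A^5$. If $u_0,\dots,u_5$ are the rows of $u\ne0$, then
$$\mathbf rau=u_0+\sum_{j=1}^5(r_j+w_j)u_j.$$
If $u_1=\dots=u_5=0$, this never vanishes. Otherwise the homomorphism $w\mapsto\sum_j w_ju_j$ has infinite image, since $A$ is infinite and $D$ is a domain. So the set of $w$ for which $\mathbf rau=0$ is empty or a coset of a subgroup of infinite index. By B. H. Neumann's lemma, finitely many such cosets cannot cover $A^5$. Hence a suitable $w$ exists.

(d) The fixed set of $(a,b)$ is the kernel of the continuous homomorphism $\chi\mapsto b\chi-\chi a$. On column $0$ this map is multiplication by $b-1$, so it has infinite image if $b\ne1$. If $b=1$ and $a\ne1$, the map is $\chi\mapsto\chi(1-a)$, which also has infinite image. A closed subgroup of infinite index in a compact group is nowhere dense. ∎

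### 5.4. Proof of Proposition 4

Let $\zeta\in k^\times$ have order $p$. Write $C(-,k)$ for the locally constant $k$-valued functions. Sending $u\in U$ to the function $\chi\mapsto\zeta^{\langle\chi,u\rangle}$ defines a $\Delta$-equivariant algebra isomorphism
$$k[U]\cong C(\widehat U,k).$$
On each finite subgroup of $U$, this is the finite Fourier transform.

Put $L=U\rtimes J$ and $P_0=C(\Omega,k)$, where $U$ acts by multiplication and $J$ by translation. The constant function $\xi=1$ generates $P_0$. Define
$$P=k[H]\otimes_{k[L]}P_0=\bigoplus_{gJ\in\Delta/J}C(g\Omega,k). \tag{7}$$
The algebra $C(\widehat U,k)$ acts on each summand by restriction and multiplication. Let $I$ be the annihilator of $1\otimes\xi$, so that $P=k[H]/I$.

**The ideal $I$ is finitely generated.** Divide $k[L]$ by the left ideal generated by the elements $b-1$, where $b$ ranges over a finite generating set of $J$. The quotient is the $L$-module $k[U]=C(\widehat U,k)$. The kernel of its map onto $P_0$ consists of the functions vanishing on $\Omega$. By Lemma 6(a) and compactness, the support of such a function is covered by finitely many $J$-translates of $\widehat U\setminus V$. So the kernel is generated, as a $k[L]$-module, by the indicator function of $\widehat U\setminus V$. Hence the annihilator of $\xi$ in $k[L]$ is a finitely generated left ideal, and it generates $I$.

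**The ideal $I$ is approximable.** Put
$$L_0=\{u\in U:u\varepsilon_1=0\}\rtimes J_0.$$
This is the kernel of the natural homomorphism from $L$ onto the solvable group $D^6\rtimes Q$. It acts trivially on $P_0$, because $\langle\iota(\omega),u\rangle$ depends on $u$ only through $u\varepsilon_1$. In the matrix description of $H$, the subgroup $L_0$ consists of the elements that fix the first seven standard basis columns. Since $D$ is residually finite, $L_0$ is separable. Lemma 2 applies.

**Property (2).** Let $\delta$ be the indicator function of the isolated point $c$, in the summand $C(\Omega,k)$ of (7). Let $f$ be a non-zero element of $P^s$. Regard it as a family of locally constant $k^s$-valued functions $f_{gJ}$ on the sets $g\Omega$, only finitely many of which are non-zero. Translating by $\Delta$, we may assume that $f_J\ne0$. Since $Jc$ is dense in $\Omega$, a further translation gives $f_J(c)\ne0$.

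By Lemma 6(b), $c\notin g\Omega$ when $g\notin J$. So there is a clopen subset of $\widehat U$ that meets $\Omega$ exactly in $c$ and misses the finitely many other sets $g\Omega$ that occur in $f$. Multiplying $f$ by its indicator function gives $f_J(c)\delta$, which is a non-zero element of $(k\delta)^s$.

**Property (1).** Write a non-zero element of $k[H]$ as $\rho=\sum_{g\in T}f_g\,g$, where $T\subset\Delta$ is finite, $f_g\in C(\widehat U,k)$, and $f_{g_0}\ne0$ for some $g_0\in T$. By Lemma 6(c) and (d), there is $h\in\Delta$ such that the points $ghc$, for $g\in T$, are distinct and $f_{g_0}(g_0hc)\ne0$. Then
$$\rho\,(h\delta)=\sum_{g\in T}f_g(ghc)\,gh\delta.$$
The vectors $gh\delta$ are eigenvectors of $U$ with distinct characters, so they are linearly independent. Hence $\rho(h\delta)\ne0$. ∎

## 6. Proof of Theorem A

Indices in this section are taken modulo $3$. Let $(p_1,p_2,p_3)=(7,11,13)$. Choose a finite field $k_i$ of characteristic $p_{i+1}$ that contains an element of multiplicative order $p_i$. Apply Proposition 4 to $p_i$ and $k_i$, obtaining $H_i$, $I_i$, $P_i$ and $\delta_i$.

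Let $N_i=N(H_i,I_i)$. This is a $k_i[H_i\times B_{p_{i+1}}]$-module with corner $P_i^{s_i}$ for some $s_i$. We let $\mathbf H=H_1\times H_2\times H_3$ act on $N_i$ as follows:

* $H_i$ acts in the given way;
* $H_{i+1}$ acts through its retraction onto $B_{p_{i+1}}$;
* $H_{i+2}$ acts trivially.

Let $k_i^\times$ act by scalars on $N_i$ and trivially on the other two modules. Put $N=N_1\oplus N_2\oplus N_3$ and
$$G_0=N\rtimes\mathbf H,\qquad G=N\rtimes(\mathbf H\times k_1^\times\times k_2^\times\times k_3^\times).$$
The group $G$ is infinite and has the structure stated in Theorem A. Since $G_0$ is normal of finite index in $G$, it suffices to verify property (T), soficity and finite presentability for $G_0$.

**Property (T).** The group $G_0$ is the product of the three subgroups $N_i\rtimes B_{p_{i+1}}$ and the subgroup $\mathbf H$. These are Kazhdan by Propositions 3(1) and 4.

**Soficity.** The natural homomorphism
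$$G_0\longrightarrow\prod_{i=1}^3\Big(N_i\rtimes(H_i\times B_{p_{i+1}})\Big)$$
is injective. Each factor is sofic by Proposition 3(3).

**Finite presentability.** Each group $N_i\rtimes\mathbf H$ is finitely presented, by Proposition 3(2) with $B'=H_{i+1}\times H_{i+2}$. So their amalgam over $\mathbf H$, which is $(N_1*N_2*N_3)\rtimes\mathbf H$, is finitely presented.

By Proposition 3(1), there is $\nu_i\in N_i$ whose $H_{i+1}$-conjugates generate $N_i$. Add the three relations $[\nu_i,\nu_{i+1}]=1$. The group $H_{i+2}$ centralizes $\nu_i$, and its conjugates of $\nu_{i+1}$ generate $N_{i+1}$. So $\nu_i$ commutes with $N_{i+1}$ in the quotient. Conjugating by $H_{i+1}$, which normalizes $N_{i+1}$, shows that all of $N_i$ commutes with $N_{i+1}$. The quotient is therefore $G_0$.

**Finite discriminability.** An element of $G/N$ with components $h_i\in H_i$ and $\kappa_i\in k_i^\times$ acts on the corner of $N_i$ as $\kappa_ih_i\in k_i[H_i]$. Each $P_i$ is faithful, so $G/N$ acts faithfully on $N$.

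Let $\Xi$ be a non-trivial normal subgroup of $G$. If $g\in\Xi\setminus N$, then $[g,\nu]\ne1$ for some $\nu\in N$. Thus $\Xi\cap N$ is non-trivial in all cases. The groups $N_i$ have distinct prime exponents, so $\Xi\cap N_i$ is non-trivial for some $i$.

By Proposition 3(4), $\Xi$ meets the corner $P_i^{s_i}$ non-trivially. The intersection is invariant under $H_i$ and $k_i^\times$, so it is a $k_i[H_i]$-submodule. By Proposition 4(2), $\Xi$ meets the finite set
$$\bigcup_{i=1}^3\big((k_i\delta_i)^{s_i}\setminus\{0\}\big).$$

Hence $G$ is finitely presented and finitely discriminable, and so it is isolated. ∎

**Proof of Corollary B.** An infinite Kazhdan group is not amenable. Since $G$ is isolated, it is not a limit of amenable groups. In particular, it is neither LEF nor residually finite. The assertion about centralizers now follows from [AT, Theorem A], quoted in the introduction.

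It remains to show that every elementary sofic Kazhdan group is LEF. By [Cor, Section 2], the elementary sofic groups are built from the trivial group by transfinite iteration of directed unions, marked limits and extensions with amenable quotient. We argue by induction on the stage at which a Kazhdan group appears.

A Kazhdan group is finitely generated, so it cannot first appear as a directed union. If it is a marked limit of earlier groups, then these are eventually Kazhdan, because property (T) is open [Sh]. They are LEF by induction, and so is their limit. If it is an extension of an earlier group with amenable quotient, then the quotient is finite and the kernel is Kazhdan. The kernel is LEF by induction, and a finite extension of an LEF group is LEF. Hence $G$ is not elementary sofic. ∎
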